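\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem*{claim*}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\sh}[1]{[\![#1]\!]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\title[Multi-Valued Harmonic Spinors]{Multi-Valued Harmonic Spinors: Regularity of the Branching Locus and Optimal Regularity near Points of Order $1/Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
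We study $Q$-valued solutions of Dirac type equations in $n\geq 3$ dimensions near points at which they resemble $z^{1/Q}$. For $Q\geq 3$ the branching locus can split at such a point and need not be a manifold. \\
We prove that the graph of the solution is nevertheless an embedded topological manifold, that the branching locus is a Lipschitz $(Q-1)$-valued graph with H\"older continuous tangent planes, and that the solution has the optimal $C^{0,1/Q}$ regularity. Nothing is assumed about nearby branch points, and the coefficients only have to be H\"older continuous. For $Q=2$ we deduce the optimal $C^{0,1/2}$ estimate for all $\mathbb Z/2$ harmonic spinors of such operators. \\
The proof shares its use of flatness with work of Koch, R\"uland and Shi on the thin obstacle problem. It combines a boundary Harnack estimate, which only requires flatness, with a splitting of the power sums of the sheets into harmonic functions and controlled errors.
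\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we describe the branch points of multi-valued harmonic spinors at which $Q$ sheets come together like the roots of $w^Q=z$. For $Q=2$ this is the non-degenerate case of Taubes' question about the zero locus of a $\mathbb Z/2$ harmonic spinor. For $Q\geq 3$ a new phenomenon occurs: the branching locus can \emph{split}. To our knowledge, the shape of this locus and the topology of the graph near such a point have been open in every dimension $n\geq 3$, even for constant coefficients. We determine both by an argument which shares its use of flatness with the work of Koch, R\"uland and Shi \cite{KRS} on the thin obstacle problem.\\

The setting is as follows. Let $n\geq 3$ and $S=\R^N$. Let $A^1,\dots,A^n$ be fields of skew-symmetric $N\times N$ matrices on $B_1\subset\R^n$ such that
\begin{equation}\label{eq:cliff}
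A^iA^l+A^lA^i=-2g^{il}I,\qquad g=(g^{il})\mbox{ positive definite}.
\end{equation}
We denote by $\A_Q(S)$ Almgren's space of unordered $Q$-tuples in $S$ and by $\G$ its metric. A \emph{solution} is a continuous map $\psi=\sum_{j=1}^Q\sh{\psi_j}\in W^{1,2}_{loc}(B_1;\A_Q(S))$ with
\begin{equation}\label{eq:main}
A^i(x)\p_i\psi_j=F(x,\psi_j)\quad\mbox{a.e. in }B_1,\quad j=1,\dots,Q.
\end{equation}
Repeated coordinate indices are summed. For $F(x,v)=-V(x)v$ this is the local form of the equation for harmonic spinors and harmonic forms on a Riemannian manifold. If moreover $Q=2$ and $\psi_2=-\psi_1$, then $\psi$ is a $\mathbb Z/2$ harmonic spinor.

The \emph{graph}, or spectral cover, of $\psi$ is
$$\Sigma:=\{(x,v)\in B_1\times S\,|\ v\mbox{ is a value of }\psi(x)\}.$$
For $p=(x_0,v_0)\in\Sigma$ let $q(p)$ be the multiplicity of $v_0$ in $\psi(x_0)$. Near $x_0$ the sheets through $p$ form a $q(p)$-valued solution $\psi^p$. We set $\B:=\{p\in\Sigma\,|\ q(p)\geq2\}$ and call its projection to $B_1$ the \emph{branching locus}.\\

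We write $x=(z,t)\in\C\times\R^{n-2}$ and fix a real linear isometry $\iota:\C\to S$. Our model is
$$\Phi_Q(x):=\sum_{w^Q=z}\sh{\iota w}.$$
The following example shows what has to be expected. Holomorphic functions on $\R^4=\C^2$ are harmonic spinors for the Dolbeault--Dirac operator. Hence the roots of
\begin{equation}\label{eq:cusp}
w^3-3tw=z,\qquad (z,t)\in\C^2,
\end{equation}
form a $3$-valued solution, whose blow-up at the origin is $\Phi_3$. Its branching locus is the cusp $\{z^2=4t^3\}$, and the origin is the only point at which all three sheets meet. The graph, on the other hand, is a manifold with coordinates $(w,t)$.

\subsection{Main results}

We fix $\mu\in(0,1)$. A \emph{Clifford system} consists of constant skew-symmetric matrices $\gamma_1,\dots,\gamma_n$ which satisfy \eqref{eq:cliff} with $g=I$. We say that the coefficients have \emph{size} at most $\epsilon$ if, for some Clifford system,
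$$\max_i\|A^i-\gamma_i\|_{C^{0,\mu}(B_1)}+\|F\|_{C^{0,\mu}(B_1\times S)}\leq\epsilon .$$

\begin{defi}[Flatness]
A $Q$-valued solution is \emph{$\epsilon$-flat of order $Q$} if its coefficients have size at most $\epsilon$ and $\sup_{B_1}\G(\psi,\Phi_Q)\leq\epsilon$.
\end{defi}

For harmonic spinors this holds after rescaling at every zero at which some blow-up equals $\Phi_Q$ (cf. Section \ref{sec:mfd}). Our main result states that all flat solutions share the qualitative features of \eqref{eq:cusp}.

\begin{thm}\label{thm:main}
Let $Q\geq2$. There are constants $\epsilon_0,\kappa,C>0$, depending only on $n,N,Q,\mu$, with the following property. Let $\psi$ be $\epsilon$-flat of order $Q$ with $\epsilon\leq\epsilon_0$, and let $U:=\{t\in\R^{n-2}|\ |t|<1/4\}$.
\begin{itemize}
\item[(i)] (Topology) There are continuous maps $Z,Y$ on $\{w\in\C|\ |w|<1/4\}\times U$, with values in $\C$ and $\iota(\C)^\perp$ respectively, such that
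$$\Sigma\cap\{t\in U,\ |\iota^Tv|<1/4\}=\{(Z(w,t),t,\iota w+Y(w,t))\}.$$
In particular, this part of $\Sigma$ is an embedded topological ball.
\item[(ii)] (Blow-ups) Let $p=(x_0,v_0)\in\B$ with $x_0\in B_{1/2}$, and let $q=q(p)$. There are an isometry $\iota_p:\C\to S$ and a surjective real linear map $\ell_p:\R^n\to\C$ such that
\begin{equation}\label{eq:blowup}
\frac{\psi^p(x_0+rx)-v_0}{r^{1/q}}\ \longrightarrow\sum_{w^q=\ell_p(x)}\sh{\iota_pw}\quad\mbox{as }r\to0,
\end{equation}
locally uniformly. The planes $\Pi_p:=\iota_p(\C)$ and $L_p:=\ker\ell_p$ satisfy
\begin{equation}\label{eq:holder}
|\Pi_p-\Pi_{p'}|+|L_p-L_{p'}|\leq C|p-p'|^\kappa
\end{equation}
for any two such points.
\item[(iii)] (Branching locus) For each $t\in U$ the set $\B_t$ of points of $\B$ with this value of $t$ is finite, and $\sum_{p\in\B_t}(q(p)-1)=Q-1$. The map
$$\zeta:U\to\A_{Q-1}(\C),\qquad \zeta(t):=\sum_{p\in\B_t}(q(p)-1)\sh{z(p)},$$
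has Lipschitz constant at most $C\epsilon^\kappa$. Each $L_p$ is the graph of a linear map $\Lambda_p:\R^{n-2}\to\C$, and for every $t_0\in U$
\begin{equation}\label{eq:diff}
\G\Big(\zeta(t),\sum_{p\in\B_{t_0}}(q(p)-1)\sh{z(p)+\Lambda_p(t-t_0)}\Big)=o(|t-t_0|).
\end{equation}
\item[(iv)] (Optimal regularity) $\G(\psi(x),\psi(y))\leq C|x-y|^{1/Q}$ for all $x,y\in B_{1/2}$.
\end{itemize}
\end{thm}

Thus, near the axis, sheets only meet at genuine branch points, and no handles form on any scale. For $Q=2$ the branching locus is a $C^{1,\kappa}$ submanifold. In this case no closeness assumption is needed for the optimal regularity:

\begin{thm}[Optimal regularity]\label{thm:opt}
Let $\psi=\sh{\psi_1}+\sh{-\psi_1}$ solve \eqref{eq:main} with $F(x,v)=-V(x)v$. Assume that the $C^{0,\mu}(B_1)$ norms of $A^i$ and $V$ are at most $\Lambda$ and that $g\geq\Lambda^{-1}$. Then
$$\|\psi\|_{C^{0,1/2}(B_{1/2})}\leq C(n,N,\mu,\Lambda)\|\psi\|_{L^2(B_1)}.$$
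Moreover, there is $\kappa=\kappa(n,N,\mu)>0$ such that near every zero $x_0$ either the zero set is a $C^{1,\kappa}$ submanifold of codimension two, or $|\psi(x)|=O(|x-x_0|^{1/2+\kappa})$.
\end{thm}

We also classify the entire solutions which are asymptotic to $\Phi_Q$ (Proposition \ref{prop:entire}). The limits of our results are listed in Section \ref{sec:open}.

\subsection{Literature and context}

Taubes \cite{Tau14} introduced $\mathbb Z/2$ harmonic spinors in connection with limits of gauge theoretic equations. In dimensions three and four he proved that the zero locus has codimension at least two, that the vanishing order is at least $1/2$, and that the branching locus has a dense open part which is a differentiable submanifold. Zhang \cite{Zha17} proved rectifiability. Recently, Li, Parise and Zhang \cite{LPZ26} showed that, for smooth or analytic data, the branching locus is a smooth or analytic submanifold near each point of frequency $1/2$. This is the closest earlier result. For $Q=2$ and smooth data its conclusion is stronger than ours, and what we add for $Q=2$ is only the passage to H\"older coefficients. Spinors and forms with more than two values arise in the proposals of Doan and Walpuski \cite{DW19} and as the spectral covers of Pantev and Wijnholt \cite{PW11}.\\

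For constant coefficients and $F=0$, solutions are Dirichlet minimizers in the sense of Almgren \cite{Alm00}, \cite{DS11} (cf. Lemma \ref{lem:calib}). The singular set of a minimizer is rectifiable by \cite{DMSV18} and \cite{KW17}, and Krummel and Wickramasekera \cite{KW17} also prove uniqueness of blow-ups at almost every branch point. Krummel \cite{Kru14} proves that the branch set of a two-valued minimizer is analytic where the frequency is locally constant. The descriptions of a whole neighborhood of a branch point that we know of in this theory require that the points at which all sheets meet leave no gaps. This fails in \eqref{eq:cusp}, and Theorem \ref{thm:main} makes no such assumption. For related work on the local topology of area minimizing currents we refer to \cite{KW26}.

\subsection{Difficulties and strategy}

Near a regular free boundary point, the differential of a solution of the thin obstacle problem extends by reflection to a two-valued harmonic $1$-form which branches along the free boundary. This suggests a comparison with the method of \cite{KRS}, from which we take the idea that flatness of the free boundary on each scale can replace its smoothness in a boundary Harnack argument. Two other features of that method have analogues here. First, a function with a rough right hand side in divergence form is split into a main part and a controlled error. Second, the free boundary is analyzed \emph{before} the optimal regularity of the solution.\\

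There are two obstructions. The first is that \eqref{eq:main} has no comparison principle, so the barriers of \cite{KRS} are not available. We write $\psi=\iota h+\chi$ with $\chi$ orthogonal to a plane $\Pi=\iota(\C)$ and prove a boundary Harnack estimate for $\chi$ by energy and compactness methods (compare Andersson's treatment of the Lam\'e system \cite{And16}). It shows that, after tilting $\Pi$, the component $\chi$ decays faster than $h$.

This does not yet locate the branching locus. For that we use the power sums $\sum_jh_j^m$, as in the classical proof of the Weierstrass preparation theorem. They are single-valued, and the Dirac equation implies that their Laplacians are divergences of vector fields of size $|\nabla\chi|$, up to errors from the coefficients. We split these functions by harmonic replacement. Since we estimate the error on one scale at a time, we do not need the Hardy potential of \cite{KRS}.\\

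The second obstruction is that for $Q\geq3$ the branching locus is not Reifenberg flat. We therefore measure the flatness of the \emph{graph}, with respect to all surfaces $P(w)=z$ with $P$ a polynomial of degree $Q$. The flatness improves until the lower order terms of $P$ become visible. On that scale the sheets separate into smaller groups, and we argue by induction on $Q$. The proof of Theorem \ref{thm:main} uses no monotonicity formula for the frequency.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains a priori estimates and notation. In Section \ref{sec:branch} we prove parts (i)--(iii) of Theorem \ref{thm:main}. The main tool is Proposition \ref{prop:step}, whose proof is given in Section \ref{sec:step}. In Section \ref{sec:opt} we prove part (iv) and Theorem \ref{thm:opt}. Section \ref{sec:var} treats manifolds and entire solutions.

\section{Preliminaries}\label{sec:prelim}

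\subsection{Auxiliary results}

Given a Clifford system, we set $D_0:=\gamma_i\p_i$. Linear maps and $D_0$ act on each sheet, and norms of $Q$-valued maps include the sum over the sheets. We use the Sobolev calculus of \cite{DS11} and the following known facts.
\begin{itemize}
\item[(F1)] There is $\alpha_0=\alpha_0(n,N,Q)\in(0,1/4)$ such that every Dirichlet minimizer $u$ in $B_r$ with trace in $W^{1,2}(\p B_r)$ satisfies
$$(n-2+4\alpha_0)\int_{B_r}|\nabla u|^2\leq r\int_{\p B_r}|\nabla_{\tan}u|^2$$
\cite[Proposition 3.10]{DS11}.
\item[(F2)] Morrey's criterion for H\"older continuity holds for $Q$-valued maps \cite[Proposition 2.14]{DS11}.
\item[(F3)] A $Q$-tuple of complex numbers $w_j$ is determined by the sums $f_m=\frac1Q\sum_jw_j^m$, $1\leq m\leq Q$. We have $|w_j|\leq C\max_m|f_m|^{1/m}$, and on bounded sets the tuple is a $C^{0,1/Q}$ function of $(f_1,\dots,f_Q)$. This follows from Newton's identities and the H\"older continuity of the roots of a monic polynomial.
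\item[(F4)] If $A^i$ is H\"older continuous and close to $\gamma_i$, a single-valued solution of $A^i\p_iu=G$ solves the system $D_0(A^i\p_iu)=D_0G$, which is a perturbation of $-\Delta$. Hence the interior $W^{1,p}$ and Schauder estimates hold.
\end{itemize}

If $\psi$ is a solution, then so is $\sigma^{-1}(\psi(x_0+rx)-v_0)$, with coefficients
\begin{equation}\label{eq:scale}
A^i(x_0+rx)\quad\mbox{and}\quad \frac r\sigma F(x_0+rx,v_0+\sigma v).
\end{equation}
The linear change of variables $g(x_0)^{1/2}$ turns the matrices $A^i(x_0)$ into a Clifford system.\\

The next lemma is the usual calibration argument. For holomorphic varieties it can be found in \cite{Spa10}, and related identities for spinors are used in \cite{Tau14}, \cite{Zha17}.

\begin{lem}\label{lem:calib}
Let $u\in W^{1,2}(\Omega;\A_Q(S))$. The integral $\int_\Omega(|\nabla u|^2-|D_0u|^2)$ does not change if $u$ is modified, within $W^{1,2}$, on a compact subset of $\Omega$. In particular, solutions of $D_0u=0$ are Dirichlet minimizers.
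\end{lem}

\begin{proof}
For smooth single-valued $u$ the Clifford relations give $|D_0u|^2-|\nabla u|^2=\sum_{i\neq l}\p_i\langle\gamma_iu,\gamma_l\p_lu\rangle$. Thus, for $\varphi\in C_c^\infty(\Omega)$,
$$\int\varphi\,(|\nabla u|^2-|D_0u|^2)=\sum_j\sum_{i\neq l}\int\p_i\varphi\,\langle\gamma_iu_j,\gamma_l\p_lu_j\rangle .$$
This is Stokes' theorem on the graph of $u$. It remains true for Lipschitz $Q$-valued maps, as their graphs are currents without boundary in $\Omega\times S$ \cite[Theorem 2.1]{DS15}. It extends to $W^{1,2}$ by Lipschitz approximation \cite[Proposition 4.4]{DS11}. Now take $\varphi=1$ near the compact set.
\end{proof}

\begin{lem}[A priori estimates]\label{lem:apriori}
There is $\delta_0>0$ such that the following holds. Let $u\in W^{1,2}_{loc}(B_2;\A_Q(S))$ satisfy $|A^i\p_iu_j|\leq M$, where $|A^i-\gamma_i|\leq\delta\leq\delta_0$. Then
\begin{equation}\label{eq:hoelderest}
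\|u\|_{C^{0,\alpha_0}(B_{3/2})}+\|\nabla u\|_{L^2(B_{3/2})}\leq C(\|u\|_{L^2(B_2)}+M).
\end{equation}
For every orthogonal projection $R$ of $S$,
\begin{equation}\label{eq:cacc}
\|\nabla Ru\|_{L^2(B_1)}\leq C(\|Ru\|_{L^2(B_{3/2})}+\|D_0u\|_{L^2(B_{3/2})}).
\end{equation}
\end{lem}

\begin{proof}
Let $\varphi$ be a cut-off function. We apply Lemma \ref{lem:calib} to $\sum_j\sh{u_j+s\varphi^2Ru_j}$ and differentiate at $s=0$. This gives
$$\sum_j\int\langle\nabla u_j,\nabla(\varphi^2Ru_j)\rangle=\sum_j\int\langle D_0u_j,D_0(\varphi^2Ru_j)\rangle,$$
and therefore $\int\varphi^2|\nabla Ru|^2\leq C\int(|\nabla\varphi|^2|Ru|^2+\varphi^2|D_0u|^2)$. This proves \eqref{eq:cacc}. Since
\begin{equation}\label{eq:D0}
|D_0u_j|\leq M+C\delta|\nabla u_j|,
\end{equation}
the choice $R=I$ bounds $\|\nabla u\|_{L^2(B_{7/4})}$ by the right hand side of \eqref{eq:hoelderest}.

Let $I(r):=\int_{B_r(x)}|\nabla u|^2$ for $x\in B_{13/8}$ and $r\leq1/8$. We compare $u$ with the minimizer in $B_r(x)$ which has the same trace. By Lemma \ref{lem:calib}, (F1) and \eqref{eq:D0}, for a.e. $r$,
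$$I(r)\leq\frac{rI'(r)}{n-2+4\alpha_0}+C\delta^2I(r)+CM^2r^n .$$
For small $\delta_0$ this yields $(n-2+2\alpha_0)I\leq rI'+CM^2r^n$. Integration gives $I(r)\leq Cr^{n-2+2\alpha_0}(I(1/8)+M^2)$, and we conclude by (F2).
\end{proof}

The following algebraic fact connects the Dirac equation with the power sums.

\begin{lem}\label{lem:herm}
Let $\iota:\C\to S$ be an isometry. For $\xi=\xi'+\ii\xi''\in\C^n$ set $\mathcal D\xi:=\gamma_i\iota(\xi_i)$, so that $D_0(\iota f)=\mathcal D\nabla f$ for complex valued $f$. Then, for all $\lambda\in\C$,
$$|\mathcal D(\lambda\xi)|=|\lambda|\,|\mathcal D\xi|,\qquad|\mathcal D\xi|^2\geq|\xi'|^2+|\xi''|^2-2|\xi'\wedge\xi''| .$$
\end{lem}

\begin{proof}
We have $|\mathcal D\xi|^2=|\xi'|^2+|\xi''|^2+2\omega(\xi',\xi'')$, where $\omega(a,b):=\langle a_i\gamma_i\iota(1),b_l\gamma_l\iota(\ii)\rangle$. Since $\omega(a,a)=|a|^2\langle\iota(1),\iota(\ii)\rangle=0$, the form $\omega$ is antisymmetric. Multiplication of $\xi$ by $\lambda$ therefore multiplies both $|\xi'|^2+|\xi''|^2$ and $\omega(\xi',\xi'')$ by $|\lambda|^2$. Finally, $|\omega(a,b)|\leq|a||b|$ and antisymmetry give $|\omega(a,b)|\leq|a\wedge b|$.
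\end{proof}

\subsection{Notation}
\begin{itemize}
\item Constants depend only on $n,N,Q,\mu$ unless stated otherwise. They do not depend on $\iota$ or on the Clifford system. The exponent $\kappa$ may decrease from line to line.
\item We identify planes with the orthogonal projections onto them, and set $\Pi_0:=\iota(\C)$. For a plane $\Pi$ near $\Pi_0$, the isometry $\iota_\Pi:\C\to\Pi$ is obtained by projecting $\iota(1),\iota(\ii)$ to $\Pi$ and orthonormalizing. It depends smoothly on $\Pi$.
\item A real linear map $\ell:\R^n\to\C$ is \emph{conformal} if $\nabla\Ree\ell$ and $\nabla\Imm\ell$ are orthogonal and of equal length. We regard $z$ as such a map.
\item $\bar\psi:=\frac1Q\sum_j\psi_j$ is the average of $\psi$.
\item Given a $Q$-valued map $u$ and a plane $\Pi$, we write $u_j=\iota_\Pi h_j+\chi_j$ with $h_j\in\C$ and $\chi_j\perp\Pi$. We set $f_m:=\frac1Q\sum_jh_j^m$.
\item For $c=(c_2,\dots,c_Q)\in\C^{Q-1}$ let $|c|:=\max_m|c_m|$. The polynomial $P_c$ is the monic polynomial of degree $Q$ whose roots have the normalized power sums $0,c_2,\dots,c_Q$. We set
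$$\Phi[\Pi,\ell,c](x):=\sum_{P_c(w)=\ell(x)}\sh{\iota_\Pi w}.$$
By Newton's identities this map has $f_1=0$ and $f_m=c_m+\delta_{mQ}\ell$ for $2\leq m\leq Q$. In particular $\Phi[\Pi_0,z,0]=\Phi_Q$.
\item We measure flatness on the scale $r$ by
\begin{align*}
E(r,\Pi)&:=r^{-1/Q}\Big(\fint_{B_{2r}}|\chi|^2\Big)^{1/2},\\
\beta(r,\Pi,\ell,c)&:=\sum_{m=2}^Qr^{-m/Q}\fint_{B_{2r}}|f_m-c_m-\delta_{mQ}\ell| .
\end{align*}
\item A continuous map $u\in W^{1,2}_{loc}(B_2;\A_Q(S))$ is \emph{$\delta$-admissible} if $\bar u=0$ and $|A^i\p_iu_j|\leq\delta$ for some matrix fields with $|A^i-\gamma_i|\leq\delta$.
\end{itemize}

\section{Regularity of the Branching Locus}\label{sec:branch}

In this section we prove parts (i)--(iii) of Theorem \ref{thm:main}. They follow from a pointwise statement, in which we include $Q=1$ in order to start an induction.

\begin{prop}\label{prop:point}
For every $Q\geq1$ there are $\epsilon_0,\kappa,C>0$ such that the following holds if $\psi$ is $\epsilon$-flat of order $Q$ with $\epsilon\leq\epsilon_0$.
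\begin{itemize}
\item[(a)] Let $p=(x_0,v_0)\in\Sigma$ with $x_0\in B_{1/2}$. If $q(p)=1$, then $\psi^p$ is $C^1$ near $x_0$, and we set $T_p:=\nabla\psi^p(x_0)$. If $q(p)\geq2$, then \eqref{eq:blowup} holds for suitable $\iota_p,\ell_p$, and we set $T_p:=\iota_p\circ\ell_p$. In both cases there is $\lambda\in\C\setminus\{0\}$ with
\begin{equation}\label{eq:tilt}
|T_p-\iota\circ(\lambda z)|\leq C\epsilon^\kappa|\lambda| .
\end{equation}
\item[(b)] The estimate \eqref{eq:holder} holds for all points of $\B$ over $B_{1/2}$.
\end{itemize}
\end{prop}

For $p\in\B$ the planes $\Pi_p$ and $L_p$ are determined by the limit in \eqref{eq:blowup}. They are the range and the kernel of $T_p$. By \eqref{eq:tilt} they lie within $C\epsilon^\kappa$ of $\Pi_0$ and $\{z=0\}$.

\subsection{Flatness on all scales}

Let $Q\geq2$. Our main tool is the following estimate, which we prove in Section \ref{sec:step}.

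\begin{prop}[Improvement of flatness]\label{prop:step}
There is a constant $C_0$ such that for every $\rho\in(0,1/4]$ there are $\epsilon_1>0$ and $C_\rho$ with the following property. Let $u$ be $\delta$-admissible, let $E:=E(1,\Pi)$ and $\beta:=\beta(1,\Pi,\ell,c)$, and assume that
\begin{equation}\label{eq:small}
|\Pi-\Pi_0|+|\ell-z|+|c|+E+\beta+\delta\leq\epsilon_1 .
\end{equation}
Then there is a triple $(\Pi',\ell',c')$ such that
\begin{align}
|\Pi'-\Pi|+|\ell'-\ell|+|c'-c|&\leq C_0(E+\beta+\delta),\label{eq:drift}\\
E(\rho,\Pi')&\leq C_0\rho^{1/Q}E+C_\rho\delta,\label{eq:Edecay}\\
\beta(\rho,\Pi',\ell',c')&\leq C_0\rho^{1/Q}\beta+C_\rho(E+\delta).\label{eq:bdecay}
\end{align}
\end{prop}

We first record what $E$ and $\beta$ control.

\begin{lem}\label{lem:control}
There is $\kappa_0\in(0,1/Q]$ such that the following holds. Let $u$ be $\delta$-admissible with $\delta\leq\delta_0$, and let $E,\beta$ be as above. Assume $E+\beta\leq1$ and $|\ell|+|c|\leq\Lambda$. Then, with $C=C(\Lambda)$,
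\begin{itemize}
\item[(a)] $\sup_{B_{3/2}}|u|\leq C$, \ $\|D_0u\|_{L^2(B_{3/2})}\leq C\delta$ \ and \ $\|\nabla\chi\|_{L^2(B_1)}\leq C(E+\delta)$;
\item[(b)] $\sup_{B_1}\G(u,\Phi[\Pi,\ell,c])\leq C(E+\beta)^{\kappa_0}$;
\item[(c)] $\|D_0(\iota_\Pi f_m)\|_{L^2(B_1)}\leq C(E+\delta)$ for $2\leq m\leq Q$;
\item[(d)] $\ell$ lies within $C(E+\beta+\delta)$ of a conformal map.
\end{itemize}
\end{lem}

\begin{proof}
Since $f_1=0$, (F3) gives $|h|^2\leq C\sum_{m\geq2}|f_m|^{2/m}$. Hence $\|u\|_{L^2(B_2)}\leq C$, and (a) follows from Lemma \ref{lem:apriori} and \eqref{eq:D0}.

By (F3), the function $\G(u,\Phi[\Pi,\ell,c])$ has integral at most $C(E+\beta^{1/Q})$ over $B_{3/2}$. It is also uniformly H\"older continuous there. Interpolation gives (b).

By the chain rule, $f_m\in W^{1,2}(B_1)$ and $\nabla f_m=\frac mQ\sum_jh_j^{m-1}\nabla h_j$. Lemma \ref{lem:herm} thus yields
$$|D_0(\iota_\Pi f_m)|\leq\frac mQ\sum_j|h_j|^{m-1}|D_0(\iota_\Pi h_j)|\leq C\sum_j|D_0u_j-D_0\chi_j| .$$
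Together with (a) this proves (c).

Finally, we integrate the identity $D_0(\iota_\Pi\ell)=D_0(\iota_\Pi f_Q)-D_0(\iota_\Pi(f_Q-c_Q-\ell))$ against a fixed bump function and obtain $|D_0(\iota_\Pi\ell)|\leq C(E+\beta+\delta)$. By the second assertion of Lemma \ref{lem:herm}, the left hand side bounds the difference of the two singular values of $\ell$. This proves (d).
\end{proof}

We now fix $\alpha:=\frac12\min\{\mu,1/Q\}$ and $\rho\leq1/4$ with $C_0\rho^{1/Q}\leq\frac12\rho^\alpha$. We set $\tau:=\epsilon_1/2$ and $r_k:=\rho^k$. For $x_0\in B_{1/2}$ and $\Theta:=g(x_0)^{1/2}$ we consider the rescalings
\begin{equation}\label{eq:psik}
\psi_{(k)}(x):=\Big(\frac{r_k}8\Big)^{-1/Q}\Big(\psi\big(x_0+\tfrac{r_k}8\Theta x\big)-\bar\psi(x_0)\Big).
\end{equation}
If $\psi$ is $\epsilon$-flat, then $|\Theta-I|\leq C\epsilon$. By \eqref{eq:scale} and $1-1/Q\geq2\alpha$, the coefficients of $\psi_{(k)}$ have size at most $C\epsilon r_k^{2\alpha}$ on $B_2$.

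\begin{prop}\label{prop:iter}
Let $\psi$ be $\epsilon$-flat of order $Q$ with $\epsilon$ sufficiently small, and let $x_0\in B_{1/2}$. There is $k_*\in\{0,1,\dots,\infty\}$, and for each finite $k\leq k_*$ there is a triple $(\Pi_k,\ell_k,c^k)$, starting with $\Pi_0$ and $\ell_0=z$, such that the following holds. Here $r_*:=r_{k_*}$, and $r_\infty:=0$.
\begin{itemize}
\item[(i)] $\sup_{B_1}\G(\psi_{(k)},\Phi[\Pi_k,\ell_k,c^k])\leq C(\epsilon r_k^\alpha)^{\kappa_0}$.
\item[(ii)] $|\Pi_l-\Pi_k|+|\ell_l-\ell_k|\leq C\epsilon r_k^\alpha$ for $k\leq l\leq k_*$, and $\ell_k$ lies within $C\epsilon r_k^\alpha$ of a conformal map.
\item[(iii)] $|c^k|\leq C\epsilon r_k^\alpha+C(r_*/r_k)^{2/Q}$.
\item[(iv)] If $k_*<\infty$, then $\tau\leq|c^{k_*}|\leq C_*$ for a constant $C_*$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: The average.} The average of $\Phi_Q$ vanishes. Hence $|\bar\psi|+|A^i\p_i\bar\psi|\leq C\epsilon$, and (F4) gives $[\bar\psi]_{C^{0,3/4}(B_{7/8})}\leq C\epsilon$. The average of $\psi_{(k)}$ is thus bounded on $B_2$ by $C\epsilon r_k^{1/4}\leq C\epsilon r_k^\alpha$. Subtracting it from each sheet, we obtain a $\delta_k$-admissible map $u_{(k)}$ with $\delta_k=C\epsilon r_k^{2\alpha}$. Note that $u_{(k+1)}(x)=\rho^{-1/Q}u_{(k)}(\rho x)$.

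\emph{Step 2: Iteration.} Let $E_k,\beta_k$ be the values of $E,\beta$ on the scale $1$ for $u_{(k)}$ and the $k$-th triple. With $c^0:=(0,\dots,0,8z(x_0))$ we have $E_0+\beta_0\leq C\epsilon$ and $|c^0|\leq4$. If $|c^k|>\tau$, we stop and set $k_*:=k$. Otherwise we apply Proposition \ref{prop:step} to $u_{(k)}$ and set
$$\Pi_{k+1}:=\Pi',\qquad\ell_{k+1}:=\ell',\qquad c^{k+1}_m:=\rho^{-m/Q}c'_m .$$
Then
$$E_{k+1}\leq\tfrac12\rho^\alpha E_k+C_\rho\delta_k,\qquad\beta_{k+1}\leq\tfrac12\rho^\alpha\beta_k+C_\rho(E_k+\delta_k).$$
By induction, first $E_k\leq C\epsilon r_k^\alpha$ and then $\beta_k\leq C\epsilon r_k^\alpha$, with $C$ independent of $k$. Summing \eqref{eq:drift} gives the first part of (ii). In particular, for small $\epsilon$, condition \eqref{eq:small} holds as long as $|c^k|\leq\tau$. Since $|c^{k+1}|\leq\rho^{-1}(|c^k|+C\epsilon)$, we obtain (iv). Lemma \ref{lem:control} and Step 1 yield (i) and the second part of (ii).

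\emph{Step 3: The lower order terms.} By \eqref{eq:drift}, the number $r_k^{m/Q}c^k_m$ changes by at most $C\epsilon r_k^{m/Q+\alpha}$ in the $k$-th step. If $k_*<\infty$, its last value has modulus at most $C_*r_*^{m/Q}$. If $k_*=\infty$, it tends to zero. Summing the changes from $k$ onwards and using $m\geq2$ proves (iii).
\end{proof}

\subsection{Separation of the sheets}

On the stopping scale the solution is very close to a polynomial model which does not have a $Q$-fold point at the origin. We show that it then decomposes into flat solutions of lower order. Set $K:=Q^2+1$.

\begin{lem}\label{lem:cluster}
There is $\theta_0>0$ such that the following holds for $0<\theta\leq\theta_0$ and $\tau\leq|c|\leq C_*$. Let $\psi$ be a solution with coefficients of size at most $\theta^{K+1}$ and with
$$\sup_{B_1}\G(\psi,\Phi[\Pi_0,z,c])\leq\theta^{K+1}.$$
For every root $w_0$ of $P_c$ there are $q<Q$, $\sigma\in[\theta^K,\theta]$ and $s\in[\sigma^Q,C\sigma]$ with the following property. For $x\in B_1$, exactly $q$ values of $\sigma^{-1}(\psi(sx)-\iota w_0)$ have norm less than $3$. They form a solution which is $C\theta^{1/Q}$-flat of order $q$, with $\iota$ replaced by its composition with a rotation of $\C$.
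\end{lem}

We call this solution the \emph{cluster} at $w_0$.

\begin{proof}
Write $P_c(w_0+w)=\sum_{m=1}^Qa_mw^m$, where $a_Q=1$. If $a_m=0$ for all $m<Q$, then $P_c=(w-w_0)^Q$. As the roots of $P_c$ add up to zero, this forces $c=0$. By compactness there is thus $a_*>0$ with $a_*\leq\max_{m<Q}|a_m|\leq C$.

For two indices $m\neq m'$ with non-zero coefficients, the values of $\sigma$ for which the quotient of $|a_m|\sigma^m$ and $|a_{m'}|\sigma^{m'}$ lies in $(\theta,\theta^{-1})$ form an interval of logarithmic length at most $2|\ln\theta|$. There are fewer than $Q^2/2$ such pairs, so these intervals do not cover $[\theta^K,\theta]$. Hence there are $\sigma\in[\theta^K,\theta]$ and $q$ such that
$$|a_m|\sigma^m\leq\theta s\quad\mbox{for all }m\neq q,\qquad s:=|a_q|\sigma^q .$$
If $\theta_0<a_*$, then $\sigma^Q<a_*\sigma^{Q-1}\leq s$, and so $q<Q$. Also $s\leq C\sigma$.

On $\{|w|\leq4\}$ we have $s^{-1}P_c(w_0+\sigma w)=e^{\ii\phi}w^q+O(\theta)$ for some $\phi\in\R$. Let $|z|\leq1$. By Rouch\'e's theorem, the equation $P_c(w_0+\sigma w)=sz$ has exactly $q$ solutions in this disc, and they can be matched with the roots of $e^{\ii\phi}w^q=z$ up to an error $C\theta^{1/q}$. After the rescaling, the distance between $\psi$ and the polynomial model is at most $\theta^{K+1}/\sigma\leq\theta$. By \eqref{eq:scale} and $s\leq C\sigma$, the new coefficients have size at most $C\theta$. This proves the lemma.
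\end{proof}

Suppose that $k_*<\infty$ in Proposition \ref{prop:iter}, and write $\psi_*:=\psi_{(k_*)}$ and $c^*:=c^{k_*}$. By parts (i) and (ii) of that proposition and by (F3),
\begin{equation}\label{eq:stop}
\sup_{B_1}\G(\psi_*,\Phi[\Pi_0,z,c^*])\leq C\epsilon^{\kappa_0}.
\end{equation}
So Lemma \ref{lem:cluster} applies to $\psi_*$ whenever $C\epsilon^{\kappa_0}\leq\theta^{K+1}\leq\theta_0^{K+1}$.

\subsection{Proof of Proposition \ref{prop:point}}

\begin{proof}
\emph{Step 1: The case $Q=1$.} By Lemma \ref{lem:apriori}, the function $F(x,\psi(x))$ is H\"older continuous. By (F4), $\psi$ is therefore bounded in $C^{1,\mu'}(B_{3/4})$ for some $\mu'>0$. Interpolation with $|\psi-\iota z|\leq\epsilon$ gives (a) with $\lambda=1$. Part (b) is void.\\

From now on let $Q\geq2$, and assume the proposition for all orders less than $Q$. We fix $\theta_1\leq\theta_0$ so small that it applies to all clusters with $\theta\leq\theta_1$.\\

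\emph{Step 2: Proof of (a).} We apply Proposition \ref{prop:iter} at $x_0$. If $k_*=\infty$, then $(\Pi_k,\ell_k)$ converges to a pair $(\Pi_\infty,\ell_\infty)$ within $C\epsilon$ of $(\Pi_0,z)$, and $c^k\to0$. Hence $\psi_{(k)}\to\Phi[\Pi_\infty,\ell_\infty,0]$ uniformly on $B_1$. It follows that $\psi(x_0)=Q\sh{v_0}$. As the limit is homogeneous and $r_{k+1}/r_k$ is constant, \eqref{eq:blowup} holds with $\iota_p=\iota_{\Pi_\infty}$ and $\ell_p=\ell_\infty\circ\Theta^{-1}$. This also gives \eqref{eq:tilt}.

If $k_*<\infty$, we use Lemma \ref{lem:cluster} with $\theta:=(C\epsilon^{\kappa_0})^{1/(K+1)}$, which is at most $\theta_1$ for small $\epsilon$. By \eqref{eq:stop}, the value of $\psi_*(0)$ corresponding to $v_0$ lies within $\theta^{K+1}$ of $\iota w_0$ for some root $w_0$ of $P_{c^*}$. Hence all sheets through $p$ belong to the cluster at $w_0$. This cluster is $C\epsilon^\kappa$-flat of order less than $Q$, so (a) holds for it. Undoing the rescalings multiplies $T_p$ by a positive number and composes it with $\Theta^{-1}=I+O(\epsilon)$. The rotation of $\C$ is absorbed in $\lambda$. This proves (a).\\

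\emph{Step 3: Proof of (b).} Let $p,p'\in\B$ lie over $B_{1/2}$. We may assume that $d:=|p-p'|$ is positive and small. We apply Proposition \ref{prop:iter} at the base point $x_0$ of $p$ and distinguish two cases.
\begin{itemize}
\item \emph{Case 1: $d\geq r_*^2$.} Let $r_k$ be the smallest of the radii with $r_k\geq d^{1/4}$. Then $k\leq k_*$ and $r_*/r_k\leq d^{1/4}$. By Proposition \ref{prop:iter}, $|c^k|\leq Cd^\kappa$, and $\ell_k$ lies within $Cd^\kappa$ of a conformal map of norm close to that of $z$. After a rotation of $\R^n$ and multiplication by a constant close to $1$, the solution $\psi_{(k)}$ is thus $Cd^\kappa$-flat of order $Q$, with $\iota_{\Pi_k}$ in place of $\iota$. In the new variables both $p$ and $p'$ lie over $B_{1/2}$. By part (a), which is already proved for the order $Q$, the planes at $p$ and at $p'$ lie within $Cd^\kappa$ of one and the same pair of planes.
\item \emph{Case 2: $d<r_*^2$.} Then $k_*<\infty$. We consider the cluster which contains $p$, now with the fixed parameter $\theta=\theta_1$. Passing to it magnifies distances in $\R^n\times S$ by at most $C/r_*$. So the new distance between $p$ and $p'$ is at most $Cd/r_*\leq Cd^{1/2}$. Hence $p'$ belongs to the same cluster and lies over $B_{1/2}$. The induction hypothesis gives the bound $Cd^{\kappa/2}$.
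\end{itemize}
In both cases \eqref{eq:holder} follows.
\end{proof}

\subsection{Topology of the graph}

Part (ii) of Theorem \ref{thm:main} is contained in Proposition \ref{prop:point}. We deduce (i) and (iii) by a degree argument on two-dimensional slices.

\begin{proof}[Proof of Theorem \ref{thm:main} (i) and (iii)]
Away from $\{z=0\}$ the values of $\Phi_Q$ are distinct. For small $\epsilon$ all points of $\B$ therefore satisfy $|z|<8^{-Q}$. Let $H(x,v):=\iota^Tv$, and for $t\in U$ let
$$\Sigma_t:=\{(z,t,v)\in\Sigma\,|\ |z|\leq1/4\}.$$
This compact set lies over $B_{1/2}$.\\

\emph{Step 1: Each slice is a surface.} Near a point with $q(p)=1$, the set $\Sigma_t$ is a $C^1$ graph over the $z$-plane. By \eqref{eq:tilt}, $H$ is an orientation preserving local diffeomorphism there.

Let $p=(z_0,t,v_0)$ have $q=q(p)\geq2$. By \eqref{eq:tilt}, the map $\ell:=\ell_p(\cdot,0):\C\to\C$ is invertible. By \eqref{eq:blowup}, on a small punctured disc around $z_0$ the values of $\psi^p(\cdot,t)$ are distinct and correspond one-to-one to the roots $\omega$ of $\omega^q=\ell(z-z_0)$. So $\omega$ is a continuous local coordinate on $\Sigma_t$, and
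$$H-H(p)=\iota^T\iota_p\,\omega+o(|\omega|).$$
In particular $p$ is an isolated point of $\B_t$. Since $\B_t$ is compact, it is finite. Hence $\Sigma_t$ is a compact surface with boundary, and $z$ is a branched covering of a disc with $Q$ sheets and local degree $q(p)$ at $p$. We orient $\Sigma_t$ by this covering. By \eqref{eq:tilt}, the map $\iota^T\iota_p\circ\ell$ has positive determinant. So $\iota^T\iota_p$ and $\ell$ are both orientation preserving or both orientation reversing. It follows that $H$ has local degree $+1$ at $p$ as well.\\

\emph{Step 2: Proof of (i).} Over $\{|z|=1/4\}$ the map $\psi$ has the same monodromy as $\Phi_Q$. Thus $\p\Sigma_t$ is a single circle, on which $H$ is $\epsilon$-close to $z^{1/Q}$. As $4^{-1/Q}\geq1/2$, this curve winds once around every $w$ with $|w|<1/4$. By Step 1 the preimages of $w$ are isolated and have local degree $+1$. Hence there is exactly one.

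All points of $\Sigma$ with $|H|<1/4$ satisfy $|z|\leq(1/4+\epsilon)^Q<1/8$. Therefore $(H,t)$ is a continuous and proper bijection from $\Sigma\cap\{t\in U,\ |H|<1/4\}$ onto $\{|w|<1/4\}\times U$. So it is a homeomorphism, which proves (i).\\

\emph{Step 3: Counting the branch points.} On the part of $\Sigma_t$ over $\{|z|\leq8^{-Q}\}$ we have $|H|<1/4$. This compact surface is thus embedded in $\C$ by $H$. It has a single boundary curve, so it is a disc. The Riemann--Hurwitz formula gives $\sum_{p\in\B_t}(q(p)-1)=Q-1$.

Now let $t_0\in U$ and $p=(x_0,v_0)\in\B_{t_0}$ with $x_0=(z_0,t_0)$. Fix a small $r>0$, and let $|t-t_0|$ be much smaller than $r$. By \eqref{eq:blowup}, the graph of $\psi^p(\cdot,t)$ over $\{|z-z_0|\leq r\}$ has a single boundary curve. It is embedded in $\C$ by $H$, so it is again a disc, and its total branching order is $q(p)-1$. Adding over $p\in\B_{t_0}$, we see that these pieces contain all of $\B_t$.

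By \eqref{eq:blowup} once more, two values of $\psi^p(x)$ can only coincide where $|\ell_p(x-x_0)|=o(|x-x_0|)$. For small $r$ the branch points of the piece therefore satisfy
$$z=z_0+\Lambda_p(t-t_0)+o(|t-t_0|).$$
This is \eqref{eq:diff}. By \eqref{eq:tilt} we have $|\Lambda_p|\leq C\epsilon^\kappa$. So the pointwise Lipschitz constant of $\zeta$ is at most $C\epsilon^\kappa$ at every point of the convex set $U$, which completes the proof of (iii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}\label{sec:step}

It remains to prove the improvement of flatness. We first treat $E$ and then $\beta$.

\subsubsection{A boundary Harnack estimate}

We begin with the flat problem. Opening up the covering $z=w^Q$ turns the Laplacian into an operator of Grushin type (compare \cite{KPS15}, \cite{Kru14}). Let $\Omega_r:=\{(w,t)|\ |w|^{2Q}+|t|^2<r^2\}$ be the covering of $B_r$.

\begin{lem}\label{lem:flat}
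Let $v:\Omega_1\setminus\{w=0\}\to\Pi_0^\perp$ be locally a harmonic function of $x=(w^Q,t)$. Assume that the sum of $v$ over each fiber of the covering vanishes and that
$$\int_{\Omega_1}\big(|\nabla_wv|^2+Q^2|w|^{2Q-2}|\nabla_tv|^2\big)\,dw\,dt\leq1 .$$
Then there is a real linear map $B:\C\to\Pi_0^\perp$ with $|B|\leq C$ and $|v-Bw|\leq C|x|^{2/Q}$ in $\Omega_{1/2}$.
\end{lem}

The integral is the Dirichlet energy in the variable $x$, summed over the sheets.

\begin{proof}
The mean of $v$ over each circle $\{|w|=const,\ t=const\}$ vanishes. Poincar\'e's inequality on these circles gives $\|v\|_{L^2(\Omega_1)}\leq C$. For $w\neq0$ we have
$$\Delta_wv+Q^2|w|^{2Q-2}\Delta_tv=0 .$$
Testing with logarithmic cut-off functions in $w$, whose gradients tend to zero in $L^2$, shows that this holds in all of $\Omega_1$ in the sense of distributions. The operator is the sum of the squares of the vector fields $\p_{\Ree w}$, $\p_{\Imm w}$, $Q\Ree(w^{Q-1})\p_{t_a}$ and $Q\Imm(w^{Q-1})\p_{t_a}$. Their iterated brackets span $\R^n$ at each point, so the operator is hypoelliptic \cite{Hor67}. Thus $v$ is smooth, and $\|v\|_{C^2(\Omega_{1/2})}\leq C$ by the closed graph theorem.

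The condition on the fibers gives $v(0,t)=0$. With $B:=\nabla_wv(0,0)$, Taylor's formula yields $|v-Bw|\leq C(|w|^2+|w||t|)\leq C|x|^{2/Q}$.
\end{proof}

\begin{lem}[Boundary Harnack]\label{lem:harnack}
There is $C_1$ such that for every $\rho\in(0,1/4]$ there are $\epsilon_1>0$ and $C_\rho$ with the following property. If $u$ is $\delta$-admissible and \eqref{eq:small} holds, then there is a plane $\Pi'$ with
$$|\Pi'-\Pi|\leq C_1E,\qquad E(\rho,\Pi')\leq C_1\rho^{1/Q}E+C_\rho\delta .$$
\end{lem}

\begin{proof}
Let $C_1$ be a large constant, to be determined. Suppose that the statement fails for some $\rho$. Then there are $\delta_k$-admissible maps $u^k$ which satisfy \eqref{eq:small} with $\epsilon_1=1/k$ and with planes $\Pi^k$, such that
\begin{equation}\label{eq:contra}
E(\rho,\Pi')>C_1\rho^{1/Q}E_k+k\delta_k\quad\mbox{whenever }|\Pi'-\Pi^k|\leq C_1E_k .
\end{equation}
The choice $\Pi'=\Pi^k$ shows that $E_k>0$ and $\delta_k/E_k\to0$.\\

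\emph{Step 1: Compactness.} By Lemma \ref{lem:control} (b) and (F3), $u^k\to\Phi_Q$ uniformly on $B_1$. On every compact subset of $\Omega_1\setminus\{w=0\}$, and for large $k$, we may thus regard $u^k$ as a single-valued $W^{1,2}$ function. Its component $h^k$ converges uniformly to $w$.

Let $v^k:=\chi^k/E_k$. By Lemma \ref{lem:control} (a), the maps $v^k$ are bounded in $W^{1,2}(B_1)$. Along a subsequence they converge to a function $v$, weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$ on $\Omega_1\setminus\{w=0\}$. The limit takes values in $\Pi_0^\perp$, has vanishing sums over the fibers, and has energy at most $C$. The norms $|v^k|$ of the $Q$-tuples are bounded in $L^{2n/(n-2)}(B_1)$ by Sobolev's inequality. So their $L^2$ norms over thin neighborhoods of the axis are uniformly small. No information about the branch points of $u^k$ in these neighborhoods is needed.\\

\emph{Step 2: The limit equation.} Let $\phi$ be a test function which is supported in a small ball in one sheet, away from the axis. Let $R_k$ be the projection onto $(\Pi^k)^\perp$. Using Lemma \ref{lem:control} (a) we obtain
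$$\int\langle\nabla\chi^k,\nabla\phi\rangle\,dx=\int\langle\nabla u^k,\nabla(R_k\phi)\rangle\,dx=\int\langle D_0u^k,D_0(R_k\phi)\rangle\,dx=O(\delta_k).$$
Hence $v$ is harmonic. Lemma \ref{lem:flat} provides $B$ with $|B|\leq C$ and $|v-Bw|\leq C|x|^{2/Q}$ in $\Omega_{1/2}$.\\

\emph{Step 3: Tilting the plane.} Let $\Pi':=\{\iota_{\Pi^k}w+E_kR_kBw\,|\ w\in\C\}$. Then $|\Pi'-\Pi^k|\leq CE_k$, and
$$\dist(u^k_j,\Pi')\leq|\chi^k_j-E_kR_kBh^k_j|=E_k|v^k_j-R_kBh^k_j| .$$
By Steps 1 and 2, $\limsup_kE(\rho,\Pi')/E_k\leq C\rho^{-1/Q}\rho^{2/Q}$. The constants $C$ depend neither on $\rho$ nor on $C_1$. For large $C_1$ this contradicts \eqref{eq:contra}.
\end{proof}

\subsubsection{Splitting of the power sums}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Lemma \ref{lem:harnack} provides $\Pi'$ and \eqref{eq:Edecay}. Let $f_m$ be the power sums with respect to $\Pi$. For $\phi\in H^1_0(B_1;\C)$ we have
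\begin{equation}\label{eq:divform}
\int\langle\nabla f_m,\nabla\phi\rangle=\int\langle D_0(\iota_\Pi f_m),D_0(\iota_\Pi\phi)\rangle,
\end{equation}
since $D_0^2=-\Delta$. We split $f_m=e_m+\tilde f_m$, where $e_m\in H^1_0(B_1;\C)$ and $\tilde f_m$ is harmonic in $B_1$. Inserting $\phi=e_m$ into \eqref{eq:divform} and using Lemma \ref{lem:control} (c) shows that $e_m$ is a controlled error:
\begin{equation}\label{eq:err}
\|e_m\|_{H^1(B_1)}\leq C(E+\delta).
\end{equation}
Hence the harmonic function $\tilde f_m-c_m-\delta_{mQ}\ell$ has $L^1(B_1)$ norm, and so also $C^2(B_{1/2})$ norm, at most $C(E+\beta+\delta)$. We define $c'_m:=\tilde f_m(0)$ and $\ell'(x):=\nabla\tilde f_Q(0)\cdot x$. Then \eqref{eq:drift} holds, and on $B_{2\rho}$
$$|\tilde f_m-c'_m|\leq C\rho(E+\beta+\delta)\ \mbox{ for }m<Q,\qquad|\tilde f_Q-c'_Q-\ell'|\leq C\rho^2(E+\beta+\delta).$$
After division by $\rho^{m/Q}$, each of these bounds is at most $C\rho^{1/Q}(E+\beta+\delta)$. By \eqref{eq:err}, the errors $e_m$ contribute at most $C_\rho(E+\delta)$ to $\beta(\rho,\Pi,\ell',c')$. Finally, $u$ is bounded on $B_1$ and $|\Pi'-\Pi|\leq C_1E$. So replacing $\Pi$ by $\Pi'$ changes each $f_m$ by at most $CE$ on $B_1$. This proves \eqref{eq:bdecay}.
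\end{proof}

\section{Optimal Regularity}\label{sec:opt}

We now return to the regularity of the solution itself. As in \cite{KRS}, we first prove the optimal estimate for solutions which are close to the model, and then remove this assumption.

\subsection{The estimate for flat solutions}

\begin{proof}[Proof of Theorem \ref{thm:main} (iv)]
We argue by induction on $Q$, decreasing $\epsilon_0$ if necessary. For $Q=1$ the estimate is contained in Step 1 of the proof of Proposition \ref{prop:point}. Let $Q\geq2$. Fix $\theta$ so small that the estimate holds for all clusters with this parameter. Let $x_0,y\in B_{1/2}$, and apply Proposition \ref{prop:iter} at $x_0$. Let $\eta>0$ be a small constant. As $\psi$ is bounded, we may assume $0<|y-x_0|\leq\eta$.\\

\emph{Step 1: $|y-x_0|\geq\eta r_*$.} There is $k\leq k_*$ with $16|y-x_0|\leq r_k\leq C(\eta)|y-x_0|$. Since $\psi_{(k)}$ is bounded on $B_1$, all values of $\psi(y)$ and $\psi(x_0)$ lie within $Cr_k^{1/Q}$ of $\bar\psi(x_0)$. This gives the estimate.\\

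\emph{Step 2: $|y-x_0|<\eta r_*$.} The estimate is invariant under the rescaling \eqref{eq:psik}, up to a constant. So it suffices to show $\G(\psi_*(x),\psi_*(0))\leq C|x|^{1/Q}$ for $|x|\leq16\eta$. By \eqref{eq:stop} and (F3), every value of $\psi_*(x)$ lies within $C\epsilon^{\kappa_0}+C\eta^{1/Q}$ of $\iota w_0$ for some root $w_0$ of $P_{c^*}$. We choose $\eta$ and $\epsilon_0$ so small that this is less than $\theta^K$ and that $16\eta<\theta^{KQ}/2$. Then the value belongs to the cluster at $w_0$ and lies over $B_{1/2}$ in its variables. By the induction hypothesis it lies within $C|x|^{1/Q}$ of a value of $\psi_*(0)$.

The same holds at all points of the segment from $0$ to $x$. Along this segment the values of $\psi_*$ thus stay in a union of at most $Q$ closed balls of radius $C|x|^{1/Q}$. By continuity, the number of values in each connected component of the union is constant. Hence $\G(\psi_*(x),\psi_*(0))\leq C|x|^{1/Q}$.
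\end{proof}

\subsection{The two-valued case}

We use the following facts about a non-zero Dirichlet minimizer $u=\sh{u_1}+\sh{-u_1}$ with $u(0)=2\sh0$. Its frequency function at the origin is non-decreasing, and it is constant only if $u$ is homogeneous \cite{Alm00}, \cite{DS11}. The frequency is at least $1/2$ \cite[Section 2]{Kru14}. If $u$ is homogeneous of degree $1/2$, then, after a rotation, it is a positive multiple of $\Phi_2$ for some isometry $\iota$ \cite[Theorem 1.3]{Kru14}.

\begin{proof}[Proof of Theorem \ref{thm:opt}]
\emph{Step 1: Local bounds.} On small balls, \eqref{eq:hoelderest} with $M=Cr\sup|\psi|$ gives
$$\sup_{B_{r/2}(x)}|\psi|\leq C\Big(\fint_{B_r(x)}|\psi|^2\Big)^{1/2}+Cr\sup_{B_r(x)}|\psi| .$$
The last term can be absorbed in the usual way, by maximizing $|\psi|$ times the $n/2$-th power of the distance to the boundary of a ball. Thus the local $L^\infty$, $C^{0,\alpha_0}$ and $W^{1,2}$ norms of $\psi$ are controlled by its $L^2$ norm.\\

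\emph{Step 2: A dichotomy.} Let $J(r):=r^{-1}\fint_{B_r}|\psi|^2$.

\begin{claim*}
There is $\eta=\eta(n,N,\mu)>0$ with the following property. Assume that the $C^{0,\mu}(B_1)$ norms of $A^i-\gamma_i$ and $V$ are at most $\eta$, that $\psi$ vanishes at $0$, and that $J(1/2)\geq(1-\eta)J(1)>0$. Then, after a rotation and division by a number comparable to $J(1)^{1/2}$, the map $\psi(x/2)$ is $\epsilon_0$-flat of order $2$.
\end{claim*}

Here $F=-Vv$ is cut off for $|v|\geq2$. Suppose that the claim fails for a sequence of solutions with $\eta\to0$ and $J(1)=1$. By Step 1, a subsequence converges locally uniformly to some $u\in W^{1,2}_{loc}$, and we may assume that the Clifford systems converge. Where $u\neq2\sh0$, it is locally a limit of single-valued solutions, so $D_0u=0$ there. On the zero set $\nabla u=0$ a.e. By Lemma \ref{lem:calib}, $u$ is a Dirichlet minimizer. It vanishes at $0$ and satisfies $J_u(1/2)\geq1\geq J_u(1)$.

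Since the frequency is at least $1/2$, the function $G(r):=r^{-1}\fint_{\p B_r}|u|^2$ is non-decreasing. As $J_u(r)=n\int_0^1s^nG(rs)\,ds$, the inequality $J_u(1/2)\geq J_u(1)$ forces $G$ to be constant. Hence $u$ is homogeneous of degree $1/2$, with $J_u\equiv1$. It is therefore a fixed multiple of a rotated model. This contradiction proves the claim.\\

\emph{Step 3: Conclusion.} Let $x_0\in B_{3/4}$ be a zero. We center the coordinates at $x_0$ and normalize $g(x_0)=I$. Choose $r_0=r_0(n,N,\mu,\Lambda)$ so small that the rescaled coefficients satisfy the assumption of the claim on all scales $r\leq r_0$, and let $r_k:=2^{-k}r_0$.

If $J(r_{k+1})\leq(1-\eta)J(r_k)$ for all $k$, then Step 1 gives $|\psi(x)|\leq C\|\psi\|_{L^2(B_1)}|x|^{1/2+\kappa}$ near $0$. Otherwise let $k$ be the first index for which this inequality fails. Then $J(r_l)\leq J(r_0)$ for $l\leq k$, and the claim applies on the scale $r_k$. By Theorem \ref{thm:main} (iv),
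$$|\psi(x)|\leq CJ(r_0)^{1/2}|x|^{1/2}\quad\mbox{for }|x|\leq r_k/4,$$
and for $r_k/4\leq|x|\leq r_0/2$ this bound follows from Step 1. Moreover, the zero set of $\psi$ is its branching locus. By Theorem \ref{thm:main} (ii) and (iii), it is near $x_0$ the graph of an everywhere differentiable Lipschitz function with H\"older continuous derivative. This proves the stated alternative.

In both cases $|\psi(x)|\leq C\|\psi\|_{L^2(B_1)}|x-x_0|^{1/2}$ near every zero $x_0\in B_{3/4}$, with uniform constants. On balls without zeros $\psi$ has a single-valued branch, and the gradient estimate from (F4) applies. Combining the two bounds gives the $C^{0,1/2}$ estimate.
\end{proof}

\section{Variants}\label{sec:var}

\subsection{Dirac operators on manifolds}\label{sec:mfd}

Consider a Dirac bundle over a Riemannian manifold, with a $C^{1,\mu}$ metric, a $C^{0,\mu}$ Clifford multiplication and a $C^{0,\mu}$ connection. In an orthonormal trivialization its Dirac operator has the form $A^i\p_i+V$. This includes $d+d^*$ on differential forms, and also operators between half-spinor bundles, by passing to the direct sum.

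Let $\psi$ be a $Q$-valued harmonic section with $\psi(x_0)=Q\sh0$, and choose coordinates with $g(x_0)=I$. Suppose that $\sigma_k^{-1}\psi(x_0+r_kx)\to\Phi_Q$ uniformly on $B_1$ for some $r_k\to0$ and $\sigma_k>0$. The rescaled right hand side is $-r_kV(x_0+r_kx)v$, and we may cut it off for $|v|\geq2$. The size of the coefficients then tends to zero. Hence all conclusions of Theorem \ref{thm:main} hold near $x_0$.

\subsection{Entire solutions}

The iteration can also be started at infinity.

\begin{prop}\label{prop:entire}
Let $Q\geq2$, and let $\psi$ be a $Q$-valued solution of $D_0\psi=0$ in $\R^n$ with $\bar\psi=0$. Assume that $R_l^{-1/Q}\psi(R_lx)\to\Phi_Q$ uniformly on $B_1$ for some sequence $R_l\to\infty$. Then there is a monic polynomial $P$ of degree $Q$ such that
$$\psi(z,t)=\sum_{P(w)=z}\sh{\iota w}.$$
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:iter} at the origin to $R_l^{-1/Q}\psi(R_lx)$, with $\epsilon=\epsilon_l\to0$. In the original variables the $k$-th scale is $R_lr_k/8$. If $k_*<\infty$, then by parts (i) and (iv) the tuple $\psi_{(k_*)}(0)$ has norm bounded from below. Hence $R_lr_*\leq C|\psi(0)|^Q$ for all large $l$.

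Given a large $M$, we can therefore choose $k\leq k_*$ with $M\leq R_lr_k/8\leq M/\rho$. By parts (i)--(iii), $\psi$ lies within $o(1)$ of a model $\Phi[\Pi,\ell,c]$ on $B_M$ as $l\to\infty$, where $(\Pi,\ell)\to(\Pi_0,z)$ and $c$ stays bounded. Thus $\psi=\Phi[\Pi_0,z,c]$ on $B_M$ for some $c$. As $c$ is determined by $\psi(0)$, it does not depend on $M$.
\end{proof}

\subsection{Open questions}\label{sec:open}

We do not prove that the maps $Z$ and $Y$ are smooth when the coefficients are smooth and $Q\geq3$. We also do not determine the best exponent $\kappa$ in \eqref{eq:holder}. Our argument does not apply to blow-ups $z^{k/Q}$ with $k\geq2$, since $\chi$ may then contain terms of lower order than $h$. Finally, Lemma \ref{lem:control} (c) uses the first order equation. We do not know whether Theorem \ref{thm:main} holds for all Dirichlet minimizers close to $\Phi_Q$.

\end{document}
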